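\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\bu}{\bullet}
\newcommand{\lon}{\longrightarrow}
\newcommand{\ot}{\otimes}

\begin{document}

\title{Super-exponential growth of the integral cohomology\\
of $\cM_{g,m}$ below the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $m\geq 0$ and $\varepsilon>0$, the integral and the mod $2$ cohomology of the moduli stack $\cM_{g,m}$ grow super-exponentially with $g$ in each degree $k\geq (2+\varepsilon)g$. For $k=2g+j$ with $1\leq j\leq 3g/2$, the torsion subgroup of $H^k(\cM_{g,m};\Z)$ needs at least $\lfloor (j/C)^{j/3}\rfloor$ generators, where $C$ depends only on $m$. Super-exponential growth of mod $2$ cohomology far below the middle degree also holds for the moduli space of surfaces with one boundary component, which is a manifold.
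\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Graph complexes and the cohomology of $\cM_{g,m}$}
Ribbon graphs give a finite combinatorial model for the moduli space $\cM_{g,m}$ of genus $g$ curves with $m\geq 1$ marked points \cite{Pe,Ko}. Merkulov \cite{Me} has recently shown that in characteristic zero ribbon quivers with vertices of valency at most four suffice. Behind the search for such models lies a basic question: how large is the cohomology of $\cM_{g,m}$, and in which degrees is it large?

Harer and Zagier \cite{HZ} deduced from the Euler characteristic that the sum of the Betti numbers grows faster than any exponential function of $g$. Their argument determines only the parity of the degrees responsible for this. Results in specified degrees concern mostly the two ends of the range. Below degree about $2g/3$ the cohomology is stable, and is known both over $\Q$ \cite{MW} and over finite fields \cite{Ga}. Graph complexes give exponential lower bounds in degree $4g-6$ \cite{CGP} and in finitely many degrees just below it \cite{PW}. In between, loci of double covers give individual non-tautological classes in degrees $2g-2$ and $2g$ \cite{vZ,A+}.

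\subsection{Below the middle degree}
The middle degree of $\cM_{g,m}$ is $3g-3+m$. We show that the integral cohomology becomes super-exponentially large long before it, as soon as the degree exceeds $2g$ by a positive multiple of $g$. More precisely, let $t^k_{g,m}$ be the dimension over $\F_2$ of $T/2T$, where $T$ is the torsion subgroup of $H^k(\cM_{g,m};\Z)$. We prove that
$$
\dim H^{k}(\cM_{g,m};\F_2)\ \geq\ t^{k}_{g,m}\ \geq\ g^{(k-2g)/3-o(g)}
$$
for every $k$ with $(2+\varepsilon)g\leq k\leq 7g/2$, and up to $k=5g$ when $m\geq 1$. As far as we know, no super-exponential lower bound in a degree below the middle one has been published, for any coefficients.

The classes come from the whole unstable range of a moduli space of much smaller genus $h$. We pull them back to the locus of double covers of genus $h$ curves and push them forward to $\cM_{g,m}$. This raises the degree by only $2g+2h+O(1)$, and the covering involution prevents the result from vanishing modulo $2$.

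The tools are classical. Regularity of classes detected on a central subgroup is due to Duflot \cite{D1}; we use the short proof of Broto and Henn \cite{BrH}. Its use to split Gysin sequences goes back to Atiyah and Bott \cite{AB} and to Duflot \cite{D2}. Glover and Mislin \cite{GM} detected torsion Chern classes of mapping class groups on finite cyclic subgroups. Centralizers of finite subgroups also govern Farrell cohomology (see e.g.\ \cite{GMX}), which describes the ordinary cohomology above the virtual cohomological dimension. The new point is that the unstable cohomology in genus $h$ reappears in every degree from about $2g+6h$ on.

Our result falls short of the corresponding statement over $\Q$. We do not prove that the \emph{rational} Betti numbers grow super-exponentially below the middle degree; see \S\ref{open}.

\subsection{Some notation}
The pure mapping class group of a closed genus $g$ surface with $m$ marked points is $\Ga_{g,m}$, and $\Ga_g:=\Ga_{g,0}$. We regard $\cM_{g,m}$ as a stack, so that $H^\bu(\cM_{g,m};R)=H^\bu(\Ga_{g,m};R)$ for every ring $R$. The mapping class group of a genus $g$ surface with one boundary circle, fixed pointwise, is $\Ga_g^1$. All these groups have finitely generated integral cohomology in each degree. The symbol $e(X)$ stands for the alternating sum of the rational Betti numbers of $X$. We write $H^\bu(\Z/2;\F_2)=\F_2[t]$ with $|t|=1$. The first Chern class of the sign representation of $\Z/2$ reduces to $t^2$.

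\section{\bf Reminder on moduli spaces and loci of double covers}

\subsection{Theorems of Harer and of Harer--Zagier}\label{known}
Let $h\geq 2$. We use the following facts.
\begin{itemize}
\item[(a)] $H^i(\cM_{h,1};\Q)=0$ for $i>4h-3$ \cite{H}.
\item[(b)] As $h\to\infty$, the ordinary Euler characteristics are asymptotic to the orbifold ones \cite{HZ}:
$$
e(\cM_{h,1})\sim \zeta(1-2h)\sim (-1)^h\,\frac{2\,(2h-1)!}{(2\pi)^{2h}},
\qquad
e(\cM_{h})\sim \frac{\zeta(1-2h)}{2-2h}.
$$
\item[(c)] Capping the boundary with a marked disk gives a central extension
$$
1\lon \Z\lon \Ga_h^1\stackrel{\mathrm{cap}}{\lon}\Ga_{h,1}\lon 1 .
$$
Its Euler class is, up to sign, the class $\psi\in H^2(\Ga_{h,1};\Z)$ of the cotangent line at the marked point. By the Gysin sequence, the kernel of $\mathrm{cap}^*$ consists of the multiples of $\psi$, for any coefficient ring.
\end{itemize}
By (b) we can fix $h_0\geq 2$ such that, for all $h\geq h_0$, the numbers $e(\cM_h)$ and $e(\cM_{h,1})$ have opposite signs and absolute values at least $(2h-2)!/(2\pi)^{2h}$. Put
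$$
\beta_h:=\frac{(2h-2)!}{(2h-1)^2\,(2\pi)^{2h}},\qquad\text{so that}\qquad \log\beta_h=2h\log h-O(h).
$$

\subsection{Loci of double covers}\label{loci}
Let $g\geq 3$ and $\Ga=\Ga_{g,m}$. This group acts properly on the Teichm\"uller space $\cT$, a contractible complex manifold of dimension $3g-3+m$. The stabilizer of a point is the automorphism group of the corresponding pointed curve.

Let $\sigma\in\Ga$ be represented by an orientation preserving involution of a surface $S$ which fixes the marked points. Let $h$ be the genus of $\Sigma=S/\sigma$. Then $\sigma$ has
$$
b=2g+2-4h
$$
fixed points on $S$. The fixed set $\cT^\sigma$ is a closed complex submanifold, isomorphic to the Teichm\"uller space of $\Sigma$ with its $b$ branch points marked \cite{MH}. It is therefore contractible, of dimension $3h-3+b$, and of complex codimension
\begin{equation}\label{codim}
r=g+h-2+m.
\end{equation}
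Let $G\subset\Ga$ be the centralizer of $\sigma$. Its elements are the classes of $\sigma$-equivariant diffeomorphisms of $S$ fixing the marked points, taken up to equivariant isotopy \cite{BH,MH}. In particular $G$ permutes the fixed points of $\sigma$. For a fixed point $p$ with stabilizer $G_p$, passing to the quotient gives a homomorphism
$$
q_p: G_p\lon \Ga_{h,1}
$$
which remembers only $\Sigma$ and the image of $p$. It is well defined up to conjugation.

\subsection{Two characteristic classes}\label{classes}
Let $\lambda\in H^2(\Ga;\Z)$ be the first Chern class of the Hodge bundle, whose fibre at a curve $X$ is $H^0(X,\Omega^1_X)$. Let $c\in H^4(\Ga;\Z)$ be the second Chern class of the flat bundle with fibre $H^1(X;\C)$. Real Chern classes of flat bundles vanish, so $c$ is a torsion class.

The $(-1)$-eigenspaces of $\sigma$ on these two fibres have dimensions $g-h$ and $2(g-h)$. Hence, modulo $2$,
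\begin{equation}\label{restr}
\lambda|_{\langle\sigma\rangle}=(g-h)\,t^2,\qquad
c|_{\langle\sigma\rangle}=\binom{2(g-h)}{2}t^4=(g-h)\,t^4 .
\end{equation}

Call an integer $h\geq h_0$ \emph{admissible} for $(g,m)$ if
\begin{itemize}
\item[(i)] $g-h$ is odd,
\item[(ii)] $2g+2-4h\geq \max(m,2)$, and
\item[(iii)] either $m\geq 1$ or $g>4h+1$.
\end{itemize}

\subsection{Main Theorem}\label{main}
{\it Let $m\geq 0$, and let $h$ be admissible for $(g,m)$. Then for every
$k\geq 2g+6h+2m-4$ one has}
$$
\dim H^k(\cM_{g,m};\F_2)\ \geq\ t^k_{g,m}\ \geq\ \beta_h .
$$

\medskip

The proof occupies \S 3.

\subsection{Corollary}\label{growth}
{\it For every $m\geq0$ there is a constant $C$ such that}
$$
t^{2g+j}_{g,m}\ \geq\ \left\lfloor (j/C)^{j/3}\right\rfloor
$$
{\it whenever $g\geq 3$ and $1\leq j\leq 3g/2$. If $m\geq 1$, this holds for $1\leq j\leq 3g$. Moreover, for every $\varepsilon>0$ there is $\delta>0$ such that $t^k_{g,m}\geq g^{\delta g}$ for all large $g$ and all $k\geq(2+\varepsilon)g$.}

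\begin{proof}
Let $h$ be the largest integer which satisfies (i)--(iii) and $6h\leq j-2m+4$. In the stated ranges of $j$ one has $h=j/6+O(1)$, with a constant depending only on $m$. For large $j$ this $h$ is admissible, and $\log\beta_h=\frac{j}{3}\log j-O(j)$. This gives the bound for large $j$. The remaining values of $j$ are covered by enlarging $C$ until the right hand side vanishes for them.

For the last claim take $j=\lfloor \min(\varepsilon,1) g\rfloor$. The corresponding $h$ works in the Main Theorem for all $k\geq 2g+j$.
\end{proof}

\subsection{Corollary}\label{bordered}
{\it For every $0<\varepsilon\leq 1$ one has}
$$
\sum_{i\leq (2+\varepsilon)g}\dim H^i(\Ga_g^1;\F_2)\ \geq\ g^{\varepsilon g/3-o(g)}.
$$

\begin{proof}
Apply \S\ref{known}(c) in genus $g$. It gives
$$
\dim H^k(\Ga_{g,1};\F_2)\leq \dim H^k(\Ga_g^1;\F_2)+\dim H^{k-2}(\Ga_{g,1};\F_2).
$$
Iterating, we see that $\dim H^k(\Ga_{g,1};\F_2)\leq\sum_{i\leq k}\dim H^i(\Ga^1_g;\F_2)$. Now use Corollary \ref{growth} with $m=1$ and $k=\lfloor(2+\varepsilon)g\rfloor$.
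\end{proof}

The group $\Ga_g^1$ is torsion-free, and its moduli space is an honest manifold. So the growth we find is not confined to orbifolds. In particular, every CW complex homotopy equivalent to this manifold has super-exponentially many cells of dimension at most $(2+\varepsilon)g$.

\subsection{Compatibility with Harer's vanishing theorem}
The Main Theorem gives non-zero classes in all large degrees, also above the virtual cohomological dimension. This is consistent with \cite{H}, because the classes are torsion and $\Ga_{g,m}$ contains involutions. At the other end, the threshold $2g$ cannot be lowered by using curves with involutions. For $m\geq 1$, Corollary \ref{split} below shows that the mod $2$ cohomology supported on such curves vanishes in degrees $k<2g+2m-4$.

\subsection{Example}
The mechanism is already visible for $h=0$, $m=0$ and $g$ odd. Let $[\mathcal H_g]\in H^{2g-4}(\cM_g;\Z)$ be the class of the hyperelliptic locus. This locus has the rational cohomology of a point, so $\lambda^s[\mathcal H_g]$ is a torsion class for all $s\geq 1$. By \eqref{restr}, Lemma \ref{regular} and Proposition \ref{gysin}, none of these classes vanishes modulo $2$. For large $h$ the locus of double covers has super-exponentially many classes in place of the single class $1$.

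\section{\bf A proof of Main Theorem \ref{main}}

\subsection{Plan}
The proof has three steps.
\begin{itemize}
\item[(1)] The Gysin map $\iota_*:H^i(G;\F_2)\to H^{i+2r}(\Ga;\F_2)$ is injective, and remains so after multiplication by $c\lambda^s$ (\S\S\ref{regular}--\ref{gysin}).
\item[(2)] For a suitable $\sigma$, the cohomology of $G$ is at least as large as the image of $\mathrm{cap}^*$ in genus $h$ (\S\ref{aux}).
\item[(3)] This image has rank at least $\beta_h$ in some even degree and in some odd degree, both at most $4h-3$ (\S\ref{count}).
\end{itemize}

\subsection{Lemma}\label{regular}
{\it Let $\sigma$ be a central element of order two in a group $G$. If $a\in H^d(G;\F_2)$ restricts to $t^d$ on $\langle\sigma\rangle$, then multiplication by $a$ is injective on $H^\bu(G;\F_2)$.}

\begin{proof}
This is the argument of \cite{D1,BrH}. Since $\sigma$ is central, multiplication $\mu:\langle\sigma\rangle\times G\to G$ is a homomorphism. It induces a ring map
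$$
\mu^*:H^\bu(G;\F_2)\lon H^\bu(G;\F_2)[t].
$$
This map is injective, because setting $t=0$ gives the identity. The polynomial $\mu^*a$ has degree at most $d$ in $t$. Its coefficient of $t^d$ lies in $H^0(G;\F_2)$ and is computed by restriction to $\langle\sigma\rangle$, so it equals $1$. A monic polynomial is not a zero divisor. Hence $ax=0$ implies $\mu^*x=0$, and so $x=0$.
\end{proof}

\subsection{Proposition}\label{gysin}
{\it In the setting of \S\ref{loci}, assume that $m\geq 1$ or $g>4h+1$. For $R=\Z$ and $R=\F_2$ there are Gysin maps
$$
\iota_*:H^i(G;R)\lon H^{i+2r}(\Ga;R),
$$
compatible with reduction modulo $2$, such that $(\iota_*x)|_G=\nu\cdot x$ for a class $\nu\in H^{2r}(G;\Z)$. Multiplication by $\nu$ is injective on $H^\bu(G;\F_2)$.}

\begin{proof}
We first note that a pointed curve has at most one involution with quotient of genus $h$. If $m\geq1$, its automorphism group acts faithfully on the tangent line at a marked point and is therefore cyclic. If $m=0$, we use the Castelnuovo--Severi inequality \cite{Ac}: a curve with two distinct involutions whose quotients have genera $h_1,h_2$ has genus at most $2h_1+2h_2+1$.

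Suppose that $\cT^\sigma$ meets $\ga\cT^\sigma=\cT^{\ga\sigma\ga^{-1}}$ for some $\ga\in\Ga$. At a common point, both $\sigma$ and $\ga\sigma\ga^{-1}$ are involutions with quotient of genus $h$. So they coincide, that is, $\ga\in G$. The family of translates of $\cT^\sigma$ is locally finite because the action is proper. Hence
$$
Y:=\bigcup_{\ga\in\Ga}\ga\cT^\sigma\ \cong\ \Ga\times_G\cT^\sigma
$$
is a closed $\Ga$-invariant complex submanifold of $\cT$ of codimension $r$.

Since $\cT$ and $\cT^\sigma$ are contractible, the Borel equivariant cohomology groups are $H^\bu_\Ga(\cT;R)=H^\bu(\Ga;R)$ and $H^\bu_\Ga(Y;R)=H^\bu(G;R)$. Under these identifications, restriction to $Y$ is restriction to $G$. Define $\iota_*$ as the composition
$$
H^i_\Ga(Y;R)\ \cong\ H^{i+2r}_\Ga(\cT,\cT\setminus Y;R)\lon H^{i+2r}_\Ga(\cT;R),
$$
where the first map is the Thom isomorphism of the normal bundle. Then $(\iota_*x)|_G=\nu\cdot x$, with $\nu$ the top equivariant Chern class of this bundle.

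The tangent space to $\cT^\sigma$ is the $(+1)$-eigenspace of $\sigma$, so $\sigma$ acts on each normal space by $-1$. Thus $\nu$ restricts to $t^{2r}$ on $\langle\sigma\rangle$ modulo $2$, and Lemma \ref{regular} applies.
\end{proof}

\subsection{Corollary}\label{split}
{\it Let $g\geq 3$ and $m\geq1$, and let $U\subset\cM_{g,m}$ be the open substack of pointed curves without an involution. There is a short exact sequence}
$$
0\lon\bigoplus_{\sigma}H^{k-2r_\sigma}(G_\sigma;\F_2)\lon H^k(\cM_{g,m};\F_2)\lon H^k(U;\F_2)\lon 0 ,
$$
{\it where $\sigma$ runs over the conjugacy classes of involutions of pointed curves, $G_\sigma$ is the centralizer, and $r_\sigma\geq g-2+m$ is given by \eqref{codim}.}

\begin{proof}
A pointed curve has at most one involution, so the submanifolds $Y$ attached to different conjugacy classes are disjoint. The sum of their Gysin maps, followed by restriction to their union, is therefore diagonal. It is injective by Proposition \ref{gysin}. Hence the long exact sequence of the pair $(\cM_{g,m},U)$ breaks into short exact sequences.
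\end{proof}

\subsection{An auxiliary subgroup}\label{aux}
From now on $h$ is admissible. We choose the involution as follows. Write a closed genus $h$ surface as $\Sigma=\Sigma^1\cup D$, where $D$ is a disk and $\Sigma^1$ has one boundary circle. Let $\widetilde D\to D$ be the double cover branched at $b=2g+2-4h$ interior points. As $b\geq 2$ is even, $\widetilde D$ is connected and has two boundary circles. Glue a copy of $\Sigma^1$ to each of them.

The resulting surface $S$ has Euler characteristic $2(1-2h)+(2-b)=2-2g$. Its covering involution $\sigma$ exchanges the two copies of $\Sigma^1$. Mark $m$ of the $b$ fixed points of $\sigma$, which is possible by (ii).

A diffeomorphism of $\Sigma^1$ which is the identity near the boundary acts on both copies at once, and extends by the identity over $\widetilde D$. This defines a homomorphism
$$
f:\Ga_h^1\lon G .
$$
Its image fixes every fixed point $p$ of $\sigma$. Moreover
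\begin{equation}\label{cap}
q_p\circ f=\mathrm{cap}\quad\text{up to conjugation, for every }p,
\end{equation}
because the image of $p$ in $\Sigma$ can be moved to the centre of $D$ by a diffeomorphism supported in $D$. Put
$$
\rho_i:=\operatorname{rank}\left(\mathrm{cap}^*:H^i(\Ga_{h,1};\Q)\to H^i(\Ga_h^1;\Q)\right).
$$

\subsubsection{\bf Lemma}\label{lift}
{\it For every $i$ there are $\rho_i$ classes in $H^i(G;\Z)$ whose reductions modulo $2$ are linearly independent.}

\begin{proof}
Choose a fixed point $p$ of $\sigma$, and let $n$ be the size of its $G$-orbit. For $x\in H^i(\Ga_{h,1};\Z)$ consider the transfer
$$
\widetilde x:=\operatorname{Tr}_{G_p}^G(q_p^*x)\in H^i(G;\Z).
$$
The group $f(\Ga_h^1)$ acts trivially on $G/G_p$. So the double coset formula \cite[III.9.5]{Br} and \eqref{cap} give
$$
f^*\widetilde x=\sum_{p'\in G\cdot p}f^*q_{p'}^*x=n\cdot\mathrm{cap}^*x .
$$
It follows that $A:=f^*H^i(G;\Z)$ has rank at least $\rho_i$. It is a subgroup of the finitely generated group $H^i(\Ga_h^1;\Z)$, so $\dim A/2A\geq\rho_i$. Finally, $H^i(G;\Z)\ot\F_2$ surjects onto $A/2A$, and it injects into $H^i(G;\F_2)$ by the Bockstein sequence.
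\end{proof}

\subsection{Lemma}\label{count}
{\it Let $h\geq h_0$. There are an even integer $i\leq 4h-4$ and an odd integer $i\leq 4h-3$ with $\rho_i\geq\beta_h$.}

\begin{proof}
Let $b_i=\dim H^i(\cM_{h,1};\Q)$. For the forgetful map $\varpi:\cM_{h,1}\to\cM_h$ one has $\varpi_*(\psi\cdot\varpi^*x)=(2h-2)x$. So $\varpi^*$ is injective on rational cohomology, and $b_i\geq\dim H^i(\cM_h;\Q)$.

The Euler characteristics $e(\cM_h)$ and $e(\cM_{h,1})$ have opposite signs. One of them therefore bounds the sum of the even $b_i$ from below, and the other bounds the sum of the odd $b_i$. Thus for both parities $\epsilon\in\{0,1\}$,
\begin{equation}\label{parity}
\sum_{i\equiv\epsilon\ \mathrm{mod}\ 2} b_i\ \geq\ \frac{(2h-2)!}{(2\pi)^{2h}} .
\end{equation}

By \S\ref{known}(a), only the $2h-1$ degrees $i\equiv\epsilon$ in the interval $[0,4h-3]$ contribute to this sum. Let $\rho$ be the maximum of $\rho_i$ over these degrees. By \S\ref{known}(c) one has $b_i\leq\rho_i+b_{i-2}$, so $b_i\leq(2h-1)\rho$ for each of them. Hence the left hand side of \eqref{parity} is at most $(2h-1)^2\rho$, and $\rho\geq\beta_h$.
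\end{proof}

\subsection{End of the proof}
Let $k\geq 2g+6h+2m-4$. By \eqref{codim} this means $k-2r-4\geq 4h-4$. By Lemma \ref{count} there is a degree $i\equiv k \pmod 2$ with $i\leq k-2r-4$ and $N:=\rho_i\geq\beta_h$. Write
$$
k=i+2r+4+2s,\qquad s\geq 0 .
$$
By Lemma \ref{lift} we can choose $x_1,\ldots,x_N\in H^i(G;\Z)$ which are linearly independent modulo $2$. Condition (iii) allows us to apply Proposition \ref{gysin}, and we set
$$
y_a:=c\cdot\lambda^s\cdot\iota_*x_a\ \in\ H^k(\cM_{g,m};\Z),\qquad a=1,\ldots,N .
$$
These classes are torsion because $c$ is. Their restrictions to $G$ are $c\,\lambda^s\,\nu\, x_a$.

Since $g-h$ is odd, \eqref{restr} shows that $\lambda$ and $c$ restrict to $t^2$ and $t^4$ on $\langle\sigma\rangle$. By Lemma \ref{regular} and Proposition \ref{gysin}, multiplication by $c\,\lambda^s\,\nu$ is injective on $H^\bu(G;\F_2)$. So $y_1,\ldots,y_N$ have linearly independent reductions in $H^k(\cM_{g,m};\F_2)$.

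Let $T$ be the torsion subgroup of $H^k(\cM_{g,m};\Z)$. Reduction modulo $2$ factors through $T/2T$ on $T$, so $t^k_{g,m}\geq N\geq\beta_h$. As $T$ is a direct summand, $T/2T$ injects into $H^k(\cM_{g,m};\F_2)$, which gives the other inequality. \hfill$\square$

\subsection{What remains open}\label{open}
The classes $\iota_*x_a$ themselves are non-zero modulo $2$, and we do not know whether they are torsion. If a positive proportion of them stayed linearly independent over $\Q$, the rational Betti numbers of $\cM_{g,m}$ would also grow super-exponentially below the middle degree. Our method cannot decide this, because the Euler class $\nu$ is nilpotent over $\Q$.

Corollary \ref{bordered} gives an unconditional alternative for the manifold case. By the universal coefficient theorem, for every $\varepsilon>0$ and all large $g$, either a rational Betti number of $\Ga_g^1$ or the $2$-rank of a torsion subgroup of its integral cohomology is at least $g^{\delta g}$ in some degree at most $(2+\varepsilon)g$, where $\delta=\delta(\varepsilon)>0$. We also do not know whether the exponent $1/3$ in Corollary \ref{growth} is optimal.

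\end{document}
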